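\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ecal}{\mathcal{E}}
\allowdisplaybreaks

\begin{document}

\title{Explicit construction of spherical designs of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spherical $t$-designs are equal weight rules on the sphere $S^d$ which integrate all polynomials of degree at most $t$ exactly. Bondarenko, Radchenko and Viazovska [Ann. of Math., 178 (2013), 443--452] proved by a topological argument that they exist with the optimal order $t^d$ of points. The known explicit constructions are far larger. We give an explicit construction of a spherical $t$-design with $N$ points for every $d\ge2$, every $t$ and every $N\ge C_dt^d$. The points lie on $\mathcal{O}(t^{d-1})$ circles parallel to the coordinate planes. One linear system with rational coefficients assigns a density to each circle, and the points on that circle are the zeros of a univariate polynomial given by a finite formula. All coordinates are algebraic numbers, and for fixed $d$ the construction takes time polynomial in $N$. As consequences we obtain explicit point sets with the optimal order of the integration error in every Sobolev space on the sphere, and explicit equal weight rules of degree $t$ on an interval with $\mathcal{O}(t^2)$ nodes.
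\end{abstract}

\section{Introduction}

This paper is concerned with integrals
\begin{align*}
I(f)=\int_{S^d}f(x)\rd\sigma(x)
\end{align*}
over the unit sphere $S^d\subset\RR^{d+1}$, where $\sigma$ is the normalized surface measure, and with equal weight rules
\begin{align*}
Q_X(f)=\frac1N\sum_{x\in X}f(x),
\end{align*}
where $X\subset S^d$ consists of $N$ distinct points. The set $X$ is a \emph{spherical $t$-design} if $Q_X(p)=I(p)$ for every polynomial $p$ of degree at most $t$. This notion is due to Delsarte, Goethals and Seidel \cite{DGS}, who showed that a $t$-design has at least $c_dt^d$ points. Seymour and Zaslavsky \cite{SZ} proved that designs exist for all $d$ and $t$. Polynomial bounds on their size followed in \cite{Baj,KM,Wag}, and Korevaar and Meyers \cite{KM} conjectured that $\mathcal{O}(t^d)$ points suffice. Bondarenko, Radchenko and Viazovska \cite{BRV} proved this conjecture using Brouwer degree theory.

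These existence theorems do not exhibit the points, and finding explicit designs is a long-standing problem, see \cite{BB,Xi}. Kuperberg \cite{Ku} gave an explicit equal weight rule of degree $2k+1$ on an interval with $2^k$ nodes, which leads to explicit designs on $S^2$. Xiang \cite{Xi} gave a formula for designs of every strength in every dimension, and another explicit construction was obtained from unitary designs in \cite{BNOZ}. In these works the coordinates are expressed through the zeros of explicitly given polynomials. None of them comes with a bound on the number of points which is polynomial in $t$. Designs on $S^2$ with $\mathcal{O}(t^2)$ points have been computed numerically for bounded ranges of $t$, see \cite{Wo}, and verified by interval arithmetic for $t\le100$ in \cite{CFL}. To the best of our knowledge, no explicit construction of optimal order has been available for any $d\ge2$.

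We give such a construction for all $d\ge2$. It is explicit in the same sense as the constructions above. Finitely many arithmetic operations produce a list of univariate polynomials, and the design is read off from their zeros. No limiting process or fixed point theorem is involved, so that we also obtain a new proof of the theorem of \cite{BRV}.

As in \cite{Baj,KM,Wag}, we place the points on circles. With a single family of parallel circles, those near the poles carry too little mass for the roughly $t$ points which an exact rule on a circle needs. We use instead the circles parallel to all coordinate planes, and give a circle of radius $r$ a mass proportional to $r^2$. The small circles can then be discarded at the price of an error which is uniformly small. We remove this error, together with the errors caused by discretization and by rounding the masses to integers, by perturbing the density \emph{along} each circle without changing its mass. This is possible because a variant of Kac's random walk \cite{Kac}, which moves along these circles, satisfies Doeblin's condition. The discretization is controlled by an inequality of Marcinkiewicz--Zygmund type, as in \cite{BRV,MNW}.

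It then remains to write down, for a density on the circle which is close to constant, an equal weight rule of degree $t$ with $\mathcal{O}(t)$ nodes. The existence of such rules is known \cite{GP,Kane}. We give a formula for them. The nodes form a level set of a finite Blaschke product, a device which is familiar from Szeg\H{o} quadrature and para-orthogonal polynomials \cite{JNT}. There it produces rules with unequal weights, whereas we choose the Blaschke product so that equal weights are exact.

Section~\ref{sec:results} fixes the notation and contains the two algorithms and the main theorems. The rule on the circle is analyzed in Section~\ref{sec:circle}. Section~\ref{sec:rings} provides the estimates needed to distribute the surface measure over circles. In Section~\ref{sec:sphere} we prove the main theorem and discuss the cost of the construction.

\section{Background, notation and results}\label{sec:results}

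Throughout, $d\ge2$ is fixed, and the constants implied by $\mathcal{O}$ depend only on $d$. We write $x=(x_0,\ldots,x_d)$ for points of $S^d$. We denote the unit circle in the complex plane by $\TT$ and its normalized arc length measure by $\lambda$. The integral of $f$ against a measure $\nu$ is also written $\nu(f)$.

\subsection{Polynomials on the sphere}

Let $\Pi_m$ be the space of restrictions to $S^d$ of real polynomials of degree at most $m$, and let $\Pi_m^0=\{p\in\Pi_m:I(p)=0\}$. Norms $\|\cdot\|_1$ on the sphere are taken with respect to $\sigma$.

Let $\chi$ be equal to $1$ on $[0,1]$, to $0$ on $[2,\infty)$, and to
\begin{align*}
\chi(\xi)=\frac{\int_\xi^2(v-1)^{d+1}(2-v)^{d+1}\rd v}{\int_1^2(v-1)^{d+1}(2-v)^{d+1}\rd v}
\end{align*}
on $[1,2]$. This function has $d+1$ continuous derivatives. With the Gegenbauer polynomials $C_\ell^{(d-1)/2}$ we define the kernel of de la Vall\'ee Poussin type
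\begin{align*}
\Phi_t(x,x')=\sum_{\ell=0}^{2t}\chi(\ell/t)\,\frac{2\ell+d-1}{d-1}\,C_\ell^{(d-1)/2}(x\cdot x'),
\end{align*}
which has rational coefficients. For a finite signed measure $\nu$ on $S^d$ let $(\Phi_t\nu)(x)=\nu(\Phi_t(x,\cdot))$. Then $\Phi_t\nu\in\Pi_{2t}$, and the addition theorem for spherical harmonics gives
\begin{align}\label{eq:reproduce}
I(p\,\Phi_t\nu)=\nu(p)\qquad\text{for all }p\in\Pi_t.
\end{align}

\subsection{Rings}

Let $\Ecal$ be the set of pairs $e=\{i,j\}$ with $0\le i<j\le d$. For $e\in\Ecal$ put $r_e(x)^2=x_i^2+x_j^2$, and let $y_e(x)\in\RR^{d-1}$ be the vector of the remaining coordinates. Each index lies in $d$ pairs, so that
\begin{align}\label{eq:sum_r}
\sum_{e\in\Ecal}r_e(x)^2=d\qquad\text{on }S^d.
\end{align}
For $|y|<1$, the \emph{ring} $\gamma=(e,y)$ is the circle $\{x\in S^d:y_e(x)=y\}$. Its radius is $r_\gamma=\sqrt{1-|y|^2}$. We identify it with $\TT$ by $x_i+\ri x_j=r_\gamma z$, and denote its uniform probability measure by $\lambda_\gamma$. An element of $\Pi_m$ restricts to a trigonometric polynomial of degree at most $m$ on every ring. We use the classical fact that, under $\sigma$, the vector $y_e$ is uniformly distributed in the unit ball of $\RR^{d-1}$, and $z$ is uniformly distributed on $\TT$ and independent of $y_e$.

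Let $A_ef(x)$ be the average of $f$ over all rotations of $x$ in the coordinates $i,j$, and let
\begin{align*}
Tf=\frac1d\sum_{e\in\Ecal}r_e^2\,A_ef.
\end{align*}
Then $A_e\Pi_m\subseteq\Pi_m$ and $T\Pi_m\subseteq\Pi_{m+2}$. By \eqref{eq:sum_r}, and because $r_e$ is invariant under these rotations, we have $\|Tf\|_\infty\le\|f\|_\infty$ and $I(Tf)=I(f)$.

\subsection{The results}

We begin with the construction on the circle. For an integer $\tau\ge1$ and $0\le k\le2\tau$ let $\psi_k=\min(1,2-k/\tau)$, and put $Q=6000$.

\begin{algorithm}\label{alg:circle}
For integers $\tau\ge1$ and $n\ge25000\,\tau$, a number $\alpha\in\TT$, and a real trigonometric polynomial $u$ on $\TT$ of degree at most $\tau$ with $\lambda(u)=0$ and $\|u\|_\infty\le1/3$:
\begin{enumerate}
\item Put $\zeta=e^{2\pi\ri/n}$ and $\varrho=1-n^{-2}$. With $\Omega_0=0$, set for $1\le j\le n$
\begin{align*}
\omega_j=\frac{\lfloor n/2\rfloor}{n}+u(\zeta^j),\qquad\Omega_j=\omega_1+\cdots+\omega_j,\qquad\epsilon_j=\lfloor\Omega_j\rfloor-\lfloor\Omega_{j-1}\rfloor.
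\end{align*}
\item Set
\begin{align*}
F(w)=\sum_{k=1}^{2\tau}\frac{\psi_kw^k}{k}\sum_{j=1}^n(\omega_j-\epsilon_j\varrho^k)\zeta^{jk}.
\end{align*}
\item Let $f_0,\ldots,f_{2\tau}$ be the first Taylor coefficients of $e^{-F(w)/Q}$, and set
\begin{align*}
G(w)=\sum_{k=0}^{2\tau}\psi_kf_kw^k,\qquad H(w)=G(w)^Q\prod_{j=1}^n(1-\varrho\zeta^jw)^{\epsilon_j}.
\end{align*}
\item Return $P_\alpha(z)=z^nH(1/z)-\alpha\overline{H}(z)$, where $\overline H$ has the complex conjugates of the coefficients of $H$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:circle}
The polynomial $P_\alpha$ of Algorithm~\ref{alg:circle} has degree $n$. Its zeros $z_1,\ldots,z_n$ are distinct and lie on $\TT$, and
\begin{align*}
\frac1n\sum_{l=1}^np(z_l)=\int_\TT p\,(1+u)\rd\lambda
\end{align*}
for every trigonometric polynomial $p$ of degree at most $\tau$. Each point of $\TT$ is a zero of $P_\alpha$ for exactly one $\alpha\in\TT$.
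\end{theorem}

The construction on the sphere uses a positive integer $s$ and a rational number $\rho>0$. Both depend only on $d$, and they are fixed in \eqref{eq:constants} below.

\begin{algorithm}\label{alg:sphere}
For a strength $t\ge1$ and a number of points $N$:
\begin{enumerate}
\item Put $\tau=2t+2s$, $m=\tau+2t$ and $J=\lceil m/\rho^2\rceil$. Let $\Gamma$ be the set of all rings $(e,y)$ with $e\in\Ecal$, $y\in J^{-1}\ZZ^{d-1}$ and $1-|y|^2\ge\rho$.
\item Put $Z=\sum_{\gamma\in\Gamma}r_\gamma^2$. List $\Gamma$ lexicographically, and let the integers $n_\gamma$ be the successive differences of the integer parts of the partial sums of $Nr_\gamma^2/Z$. Thus $\sum_\gamma n_\gamma=N$ and $|n_\gamma-Nr_\gamma^2/Z|<1$.
\item With $S=\sum_{k=0}^{s-1}T^k$, define the measures
\begin{align*}
\mu=\sum_{\gamma\in\Gamma}\frac{n_\gamma}{N}\lambda_\gamma,\qquad Dg=\sum_{\gamma\in\Gamma}\frac{n_\gamma}{N}\big(Sg-\lambda_\gamma(Sg)\big)\lambda_\gamma.
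\end{align*}
Solve for $g\in\Pi_{2t}^0$ the linear system
\begin{align}\label{eq:system}
g-\Phi_t(g\sigma-Dg)=\Phi_t(\sigma-\mu).
\end{align}
\item For each $\gamma\in\Gamma$, let $u_\gamma$ be the restriction of $Sg-\lambda_\gamma(Sg)$ to $\gamma$. Apply Algorithm~\ref{alg:circle} to $\tau$, $n_\gamma$, $u_\gamma$ and $\alpha=(a+\ri)/(a-\ri)$. Here $a\ge0$ is the least integer such that no zero $z$ of $P_\alpha$ has $r_\gamma\operatorname{Re}z$ or $r_\gamma\operatorname{Im}z$ in $J^{-1}\ZZ$. Let $X_\gamma\subset\gamma$ be the set of zeros.
\item Return $X=\bigcup_{\gamma\in\Gamma}X_\gamma$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $C_d$ such that the following holds for all $t\ge1$ and $N\ge C_dt^d$. Algorithm~\ref{alg:sphere} is well defined, and its output $X$ is a spherical $t$-design on $S^d$ with exactly $N$ points. The coordinates of these points are algebraic numbers. For fixed $d$, the polynomials which define $X$ can be computed exactly in time polynomial in $N$, and the coordinates can be computed to $b$ binary digits in time polynomial in $N$ and $b$.
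\end{theorem}

The order $t^d$ is best possible by \cite{DGS}. Theorem~\ref{thm:circle} is proved in Section~\ref{sec:circle} and Theorem~\ref{thm:main} in Section~\ref{sec:sphere}.

We record two consequences. The first gives explicit QMC designs, in the sense of \cite{BSSW}, for all smoothness orders at once. The second concerns equal weight rules on an interval. For the constant weight, Bernstein \cite{Be} showed that the least number of nodes of such a rule of degree $t$ has order $t^2$.

\begin{corollary}\label{cor}
Let $d\ge2$.
\begin{enumerate}
\item For $N\ge C_d$ let $X$ be the output of Algorithm~\ref{alg:sphere} with $t=\lfloor(N/C_d)^{1/d}\rfloor$. For every $\beta>d/2$, the worst-case error of $Q_X$ in the Sobolev space $H^\beta(S^d)$ is at most $C_{\beta,d}N^{-\beta/d}$.
\item For $N\ge C_dt^d$ let $X$ be the output of Algorithm~\ref{alg:sphere}. Put $\xi_k=(k,k^2,\ldots,k^d)$ and $v_k=(1-|\xi_k|^2,2\xi_k)/(1+|\xi_k|^2)\in S^d$. For some $1\le k\le dN^2$, the $N$ numbers $v_k\cdot x$, $x\in X$, are distinct. They are the nodes of an equal weight rule of degree $t$ for the probability density on $[-1,1]$ proportional to $(1-\xi^2)^{d/2-1}$.
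\end{enumerate}
\end{corollary}

\begin{proof}
Every spherical $t$-design has worst-case error at most $C'_{\beta,d}t^{-\beta}$ in $H^\beta(S^d)$, see \cite{BH}. This gives the first item. For the second, the stated density is that of $v\cdot x$ under $\sigma$, for any $v\in S^d$. If $x\ne x'$, then $(1+|\xi_k|^2)\,v_k\cdot(x-x')$ is a nonzero polynomial in $k$ of degree at most $2d$. Hence at most $2d\binom N2<dN^2$ values of $k$ produce a repeated node.
\end{proof}

The rate $N^{-\beta/d}$ in the first item cannot be improved by any cubature rule \cite{He}.

\section{Equal weight rules on the circle}\label{sec:circle}

Let $K_k(\theta)=k^{-1}\sin^2(k\theta/2)/\sin^2(\theta/2)$ be the Fej\'er kernel. The de la Vall\'ee Poussin kernel
\begin{align*}
V(\theta)=2K_{2\tau}(\theta)-K_\tau(\theta)=1+2\sum_{k=1}^{2\tau}\psi_k\cos k\theta
\end{align*}
has mean $1$, and $|V|$ has mean at most $3$. For $|\theta|\le\pi$ we have $K_k(\theta)\le\min(k,\pi^2/(k\theta^2))$. Splitting the integral at $|\theta|=\pi/k$ shows that the mean of $K_k(\theta)|\theta|^{1/2}$ over $[-\pi,\pi]$ is at most $\frac83\sqrt{\pi/k}$. Therefore
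\begin{align}\label{eq:moment}
\frac1{2\pi}\int_{-\pi}^{\pi}|V(\theta)|\,|\theta|^{1/2}\rd\theta\le\frac83(\sqrt2+1)\sqrt{\frac\pi\tau}<\frac{11.5}{\sqrt\tau}.
\end{align}

\subsection{A truncated exponential without zeros}

Only the imaginary part of the polynomial $F$ in Algorithm~\ref{alg:circle} will be shown to be bounded. The next lemma shows that this suffices.

\begin{lemma}\label{lem:zero_free}
Let $F$ be a polynomial of degree at most $2\tau$ with $|\operatorname{Im}F|\le8$ on $\TT$. Write $f=e^{-F/Q}=\sum_{k\ge0}f_kw^k$. Then $G(w)=\sum_{k=0}^{2\tau}\psi_kf_kw^k$ has no zero in the closed unit disc.
\end{lemma}

\begin{proof}
The harmonic function $\operatorname{Im}F$ is bounded by $8$ in the disc. The interior gradient estimate gives $|F'(z)|\le16/(1-|z|)$ for $|z|<1$. Take $r=1-1/(4\tau)$, so that $r^{2\tau}\ge1/2$. Since $F'$ has degree less than $2\tau$,
\begin{align*}
\max_{|z|\le1}|F'(z)|\le r^{-2\tau}\max_{|z|=r}|F'(z)|\le128\tau.
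\end{align*}
The two bounds together imply
\begin{align*}
|F'(z)|\le\frac{256\tau}{1+8\tau(1-|z|)}\qquad\text{for }|z|\le1.
\end{align*}

Let $w,w'\in\TT$ and $h=|w-w'|/2$. We integrate $F'$ along the polygonal path through $w$, $(1-h)w$, $(1-h)w'$ and $w'$. Each radial segment contributes at most $32\log(1+8\tau h)$. The middle segment has length at most $2h$ and lies in $|z|\le1-h$, so it contributes at most
\begin{align*}
64\,\frac{8\tau h}{1+8\tau h}\le64\log(1+8\tau h).
\end{align*}
Hence $|F(w)-F(w')|\le128\log(1+4\tau|w-w'|)$.

Put $\eta=128/Q<1/2$. By concavity, $(1+\xi)^\eta\le1+2\eta(\sqrt{1+\xi}-1)\le1+2\eta\sqrt\xi$ for $\xi\ge0$. Thus, for $w\in\TT$,
\begin{align*}
\left|\frac{f(we^{-\ri\theta})}{f(w)}-1\right|\le(1+4\tau|\theta|)^\eta-1\le4\eta\sqrt{\tau|\theta|}.
\end{align*}
On $\TT$, the polynomial $G$ is the convolution of $f$ with $V$. By \eqref{eq:moment} we obtain
\begin{align*}
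|G(w)-f(w)|\le46\,\eta\,|f(w)|<|f(w)|\qquad\text{for }w\in\TT.
\end{align*}
Since $f$ has no zeros, the claim follows from Rouch\'e's theorem.
\end{proof}

\subsection{Exactness of the rule}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
We have $0\le\omega_j\le1$, and therefore $\epsilon_j\in\{0,1\}$. The $n$-th roots of unity integrate trigonometric polynomials of degree at most $2\tau<n$ exactly. Hence $\Omega_n=\sum_j\epsilon_j=\lfloor n/2\rfloor$ and
\begin{align}\label{eq:target}
\sum_{j=1}^n\omega_j\zeta^{jk}=n\int_\TT z^k(1+u)\rd\lambda\qquad\text{for }1\le k\le\tau.
\end{align}

We first bound $\operatorname{Im}F$. Write $F=F_1+F_2$, where $F_1$ is obtained from $F$ by replacing $\varrho$ with $1$. From $1-\varrho^k\le kn^{-2}$ we get $|F_2|\le2\tau/n\le1$ on $\TT$. Let $\kappa_j=\Omega_j-\lfloor\Omega_j\rfloor\in[0,1)$. Then $\kappa_0=\kappa_n=0$ and $\omega_j-\epsilon_j=\kappa_j-\kappa_{j-1}$. Let $\kappa(\theta)$ be the step function which equals $\kappa_j-1/2$ on $[2\pi j/n,2\pi(j+1)/n)$, for $0\le j<n$. Summation by parts gives, for $k\ge1$,
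\begin{align*}
\sum_{j=1}^n(\omega_j-\epsilon_j)\zeta^{jk}=\sum_{j=0}^{n-1}\kappa_j\big(\zeta^{jk}-\zeta^{(j+1)k}\big)=-\ri k\int_0^{2\pi}\kappa(\theta)e^{\ri k\theta}\rd\theta.
\end{align*}
It follows that
\begin{align*}
\operatorname{Im}F_1(e^{\ri\phi})=-\int_0^{2\pi}\kappa(\theta)\,\frac{V(\theta+\phi)-1}{2}\rd\theta.
\end{align*}
As $|\kappa|\le1/2$, this is at most $2\pi$ in absolute value. So $|\operatorname{Im}F|\le2\pi+1<8$ on $\TT$.

By Lemma~\ref{lem:zero_free} and $\varrho<1$, the polynomial $H$ has no zero in the closed unit disc. Since $H(0)=1$, we can write $H(w)=\prod_{l=1}^L(1-a_lw)$ with $0<|a_l|<1$, where
\begin{align}\label{eq:degree}
L\le2\tau Q+n/2\le n-\tau-1.
\end{align}
Thus $P_\alpha$ is monic of degree $n$, and $P_\alpha(z)=0$ is equivalent to
\begin{align*}
z^{n-L}\prod_{l=1}^L\frac{z-a_l}{1-\overline{a_l}z}=\alpha.
\end{align*}
The left-hand side is a Blaschke product of degree $n$. It maps $\TT$ to $\TT$, and its argument increases strictly, by $2\pi n$ in total, as $z$ goes once around $\TT$. Hence $P_\alpha$ has $n$ distinct zeros on $\TT$, and each point of $\TT$ occurs for exactly one $\alpha$.

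Finally we compute the power sums of the zeros. By \eqref{eq:degree},
\begin{align*}
\prod_{l=1}^n(1-z_lw)=w^nP_\alpha(1/w)=H(w)-\alpha w^n\overline H(1/w)\equiv H(w)\pmod{w^{\tau+1}}.
\end{align*}
Since $\psi_k=1$ for $k\le\tau$, we also have $G^Q\equiv e^{-F}\pmod{w^{\tau+1}}$. Taking logarithms of formal power series, we find modulo $w^{\tau+1}$ that
\begin{align*}
\sum_{k=1}^{\tau}\frac{w^k}{k}\sum_{l=1}^nz_l^k\equiv F(w)+\sum_{k=1}^{\tau}\frac{w^k}{k}\sum_{j=1}^n\epsilon_j\varrho^k\zeta^{jk}\equiv\sum_{k=1}^{\tau}\frac{w^k}{k}\sum_{j=1}^n\omega_j\zeta^{jk}.
\end{align*}
By \eqref{eq:target}, the rule is exact for $z^k$ with $1\le k\le\tau$. The case $k=0$ is clear, and negative $k$ follow by complex conjugation.
\end{proof}

\section{Distribution of the surface measure over rings}\label{sec:rings}

\subsection{Two estimates for polynomials}

The two lemmas in this subsection are standard. We include their short proofs.

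\begin{lemma}\label{lem:kernel}
There is $\Lambda=\Lambda(d)\ge1$ such that $\|\Phi_t(x,\cdot)\|_1\le\Lambda$ for all $t\ge1$ and $x\in S^d$.
\end{lemma}

\begin{proof}
Let $W_\ell$ be the kernel of the $\ell$-th Ces\`aro mean of order $d$ of the spherical harmonic expansion on $S^d$. By Kogbetliantz's theorem $W_\ell$ is nonnegative, see \cite[Section~2.4]{DX}, so that $\|W_\ell(x,\cdot)\|_1=1$. Let $\chi_\ell=\chi(\ell/t)$ and $\Delta\chi_\ell=\chi_\ell-\chi_{\ell+1}$. Summation by parts, applied $d+1$ times, gives
\begin{align*}
\Phi_t=\sum_{\ell=0}^{2t-1}(\Delta^{d+1}\chi_\ell)\binom{\ell+d}{d}W_\ell.
\end{align*}
The claim follows from $|\Delta^{d+1}\chi_\ell|\le\|\chi^{(d+1)}\|_\infty t^{-d-1}$.
\end{proof}

\begin{lemma}\label{lem:osc}
For $f\in\Pi_m$ and $\delta>0$ we have
\begin{align*}
\int_{S^d}\max_{\operatorname{dist}(x',x)\le\delta}|f(x')-f(x)|\rd\sigma(x)\le\big(e^{|\Ecal|m\delta}-1\big)\|f\|_1,
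\end{align*}
where $\operatorname{dist}$ is the geodesic distance.
\end{lemma}

\begin{proof}
For $e=\{i,j\}$ let $L_e=x_i\partial_j-x_j\partial_i$. This operator preserves $\Pi_m$ and is the angular derivative on the rings $(e,y)$. A trigonometric polynomial $p$ of degree at most $m$ satisfies Bernstein's inequality $\lambda(|p'|)\le m\lambda(|p|)$, see \cite[Chapter~X]{Zy}. Integration over $y$ gives $\|L_ef\|_1\le m\|f\|_1$.

If $\operatorname{dist}(x',x)\le\delta$, then $x'=\exp(M)x$ for a skew-symmetric matrix $M$ whose entries are at most $\delta$ in absolute value. Hence $f(x')=(\exp(\sum_ec_eL_e)f)(x)$ with $|c_e|\le\delta$, and
\begin{align*}
|f(x')-f(x)|\le\sum_{k=1}^\infty\frac{\delta^k}{k!}\sum_{e_1,\ldots,e_k\in\Ecal}|L_{e_1}\cdots L_{e_k}f(x)|.
\end{align*}
The right-hand side does not depend on $x'$, and integrating it proves the lemma.
\end{proof}

\subsection{Contraction of the averaging operator}

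\begin{lemma}\label{lem:mixing}
There is $c=c(d)\in(0,1)$ such that every continuous real function $f$ with $I(f)=0$ satisfies
\begin{align*}
\|T^kf\|_\infty\le2(1-c)^{\lfloor k/(d+1)\rfloor}\|f\|_\infty\qquad\text{for all }k\ge0.
\end{align*}
\end{lemma}

\begin{proof}
The operator $T$ describes a Markov chain on $S^d$. At the point $x$, the chain picks $e\in\Ecal$ with probability $r_e(x)^2/d$ and moves to a uniformly distributed point of the ring through $x$ belonging to $e$. Put $\delta=1/(2d+2)$. Let $\nu$ be the distribution of the point of $S^d$ with $x_0>0$ for which $(x_1,\ldots,x_d)$ is uniform in $[-\delta,\delta]^d$. We show that, from any starting point, the distribution after $d+1$ steps is at least $c\nu$.

Some pair $e$ containing $0$ has $r_e(x)^2\ge1/(d+1)=2\delta$. So, with probability at least $\delta/d$, the first step leads to a point with $x_0^2\ge\delta$.

We now follow $d$ further steps, numbered $j=1,\ldots,d$. Suppose that before step $j$ we have $x_0^2\ge\delta-(j-1)\delta^2$, which is at least $\delta/2$. The pair $\{0,j\}$ is then picked with probability at least $\delta/(2d)$, and its ring has radius $r\ge\sqrt{\delta/2}>\delta$. On the half of this ring where $x_0>0$, the new coordinate $x_j$ has density
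\begin{align*}
\frac{1}{2\pi\sqrt{r^2-x_j^2}}\ge\frac1{2\pi}\qquad\text{for }|x_j|\le\delta.
\end{align*}
For such $x_j$, the new value of $x_0^2$ is $r^2-x_j^2\ge\delta-j\delta^2$. The coordinates $x_1,\ldots,x_{j-1}$ do not change in this step. By induction, the claim holds with $c=(\delta/d)(\delta^2/(2\pi d))^d$.

Consequently $T^{d+1}$ multiplies the oscillation $\max f-\min f$ by at most $1-c$, while $T$ does not increase it. Since $I(T^kf)=0$, the norm $\|T^kf\|_\infty$ is at most the oscillation of $T^kf$.
\end{proof}

\subsection{Discretization}

For $e\in\Ecal$, let $\mu_e$ be the part of the measure $\mu$ in Algorithm~\ref{alg:sphere} which comes from the rings $(e,y)$.

\begin{lemma}\label{lem:discrete}
There are $\rho_0=\rho_0(d)>0$ and $K=K(d)$ with the following property. Let $0<\rho\le\rho_0$, $m\ge1$, $J\ge m/\rho^2$ and $N\ge J^{d-1}/\rho$, and define $\Gamma$ and $n_\gamma$ as in Algorithm~\ref{alg:sphere}. Then, for all $e\in\Ecal$ and $f\in\Pi_m$,
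\begin{align*}
\left|\mu_e(f)-\frac1dI(r_e^2f)\right|\le K\rho\,\|f\|_1.
\end{align*}
\end{lemma}

\begin{proof}
Tile $\RR^{d-1}$ by half-open cubes of side $1/J$ centered at the points of $J^{-1}\ZZ^{d-1}$. Suppose that $y'$ lies in the cube with center $y$, and that $y$ or $y'$ lies in the unit ball. For $\rho_0\le1/(4\sqrt d)$ we then have
\begin{align}\label{eq:cube}
\big||y'|^2-|y|^2\big|\le2\sqrt d/J\le\rho/2.
\end{align}
For $\gamma=(e,y)\in\Gamma$, let $R_\gamma$ be the set of $x\in S^d$ for which $y_e(x)$ lies in the cube with center $y$. By \eqref{eq:cube}, this cube is contained in the open unit ball. Hence all the sets $R_\gamma$ have the same measure $v$, and $1/v=\mathcal{O}(J^{d-1})$.

For fixed $e$, let $q_e$ be equal to $r_\gamma^2$ on $R_\gamma$ for each $\gamma=(e,y)\in\Gamma$, and to zero elsewhere. Let $w_e$ be defined in the same way with the values $n_\gamma/(Nv)$. By \eqref{eq:cube}, we have $r_e^2\le2\rho$ outside these sets $R_\gamma$, and $|q_e-r_e^2|\le2\rho$ everywhere. With \eqref{eq:sum_r} this gives
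\begin{align}\label{eq:Z}
vZ=\sum_{e\in\Ecal}I(q_e)=d+\mathcal{O}(\rho).
\end{align}
We take $\rho_0$ so small that $vZ\ge d/2$. Since $|n_\gamma-Nr_\gamma^2/Z|<1$ and $1/(Nv)=\mathcal{O}(\rho)$, we obtain, uniformly on $S^d$,
\begin{align}\label{eq:weight}
w_e=\frac{q_e}{vZ}+\mathcal{O}(\rho)=\frac{r_e^2}{d}+\mathcal{O}(\rho).
\end{align}

For $x\in R_\gamma$, let $\pi_e(x)$ be the point of $\gamma$ with the same angular coordinate $z$ as $x$. Elsewhere put $\pi_e(x)=x$. Then
\begin{align*}
\mu_e(f)=\int_{S^d}w_e(x)f(\pi_e(x))\rd\sigma(x).
\end{align*}
For $x\in R_\gamma$, the first inequality in \eqref{eq:cube} and $r_\gamma\ge\sqrt\rho$ give $|r_e(x)-r_\gamma|\le2\sqrt d/(J\sqrt\rho)$. Hence
\begin{align*}
\operatorname{dist}(\pi_e(x),x)=\mathcal{O}\big(1/(J\sqrt\rho)\big)=\mathcal{O}(\rho/m).
\end{align*}
As $w_e=\mathcal{O}(1)$, Lemma~\ref{lem:osc} shows that $\mu_e(f)=I(w_ef)+\mathcal{O}(\rho)\|f\|_1$. The lemma now follows from \eqref{eq:weight}.
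\end{proof}

\section{Construction on the sphere}\label{sec:sphere}

\subsection{Exactness of the rule}

With the constants of Lemmas~\ref{lem:kernel}, \ref{lem:mixing} and~\ref{lem:discrete}, we first fix $s\ge1$ and then a rational $\rho\in(0,\rho_0]$ such that
\begin{align}\label{eq:constants}
2\Lambda(1-c)^{\lfloor s/(d+1)\rfloor}\le\frac14\qquad\text{and}\qquad\varepsilon s\Lambda\le\frac1{12},\quad\text{where }\varepsilon=|\Ecal|K\rho.
\end{align}
The numbers $\tau$, $m$ and $J$ in Algorithm~\ref{alg:sphere} are then $\mathcal{O}(t)$. Moreover, $Z\le|\Gamma|=\mathcal{O}(t^{d-1})$ and $n_\gamma>N\rho/Z-1$. We can therefore choose $C_d$ such that $N\ge C_dt^d$ implies
\begin{align}\label{eq:size}
N\ge J^{d-1}/\rho\qquad\text{and}\qquad n_\gamma\ge25000\,\tau\quad\text{for all }\gamma\in\Gamma.
\end{align}

\begin{lemma}\label{lem:system}
Let $N\ge C_dt^d$. Then the system \eqref{eq:system} has a unique solution $g\in\Pi_{2t}^0$. It satisfies $\|Sg\|_\infty\le1/6$ and
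\begin{align}\label{eq:exact}
(\mu+Dg)(p)=I(p)\qquad\text{for all }p\in\Pi_t.
\end{align}
\end{lemma}

\begin{proof}
For $g\in\Pi_{2t}^0$ put $Rg=\Phi_t(g\sigma-Dg)$. The measures $g\sigma$, $Dg$ and $\sigma-\mu$ have total mass zero. By \eqref{eq:reproduce} with $p=1$, the operator $R$ maps $\Pi_{2t}^0$ into itself, and $\Phi_t(\sigma-\mu)\in\Pi_{2t}^0$.

Let $h=Sg$. Then $h\in\Pi_\tau$, $\|h\|_\infty\le s\|g\|_\infty$ and $h-Th=g-T^sg$. On a ring $\gamma=(e,y)$, the function $A_eh$ is the constant $\lambda_\gamma(h)$. Thus, for $p\in\Pi_{2t}$,
\begin{align*}
(Dg)(p)&=\sum_{e\in\Ecal}\mu_e\big((h-A_eh)p\big),\\
I\big((h-Th)p\big)&=\sum_{e\in\Ecal}\frac1dI\big(r_e^2(h-A_eh)p\big),
\end{align*}
where the second identity uses \eqref{eq:sum_r}. The polynomials $(h-A_eh)p$ lie in $\Pi_m$ and have $L_1$-norm at most $2s\|g\|_\infty\|p\|_1$. By Lemma~\ref{lem:discrete}, we obtain
\begin{align*}
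|I(gp)-(Dg)(p)|\le\big(\|T^sg\|_\infty+2\varepsilon s\|g\|_\infty\big)\|p\|_1.
\end{align*}
We take $p=\Phi_t(x,\cdot)$. Lemmas~\ref{lem:kernel} and~\ref{lem:mixing} and the choice \eqref{eq:constants} give
\begin{align*}
\|Rg\|_\infty\le\Big(\frac14+\frac16\Big)\|g\|_\infty\le\frac12\|g\|_\infty.
\end{align*}
Similarly, Lemma~\ref{lem:discrete} and \eqref{eq:sum_r} give $|I(p)-\mu(p)|\le\varepsilon\|p\|_1$ for $p\in\Pi_{2t}$, so that $\|\Phi_t(\sigma-\mu)\|_\infty\le\varepsilon\Lambda$.

It follows that \eqref{eq:system} has a unique solution, and that $\|g\|_\infty\le2\varepsilon\Lambda$. Hence $\|Sg\|_\infty\le2\varepsilon s\Lambda\le1/6$. Finally, we multiply \eqref{eq:system} by $p\in\Pi_t$ and integrate. By \eqref{eq:reproduce}, the result is
\begin{align*}
I(gp)-\big(I(gp)-(Dg)(p)\big)=I(p)-\mu(p),
\end{align*}
which is \eqref{eq:exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
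By Lemma~\ref{lem:system}, each $u_\gamma$ is a real trigonometric polynomial of degree at most $\tau$ with mean zero and $\|u_\gamma\|_\infty\le1/3$. In view of \eqref{eq:size}, Theorem~\ref{thm:circle} applies on every ring. At most $4(2J+1)$ points $z\in\TT$ have $r_\gamma\operatorname{Re}z$ or $r_\gamma\operatorname{Im}z$ in $J^{-1}\ZZ$, and each of them excludes one value of $\alpha$. So the integer $a$ in Step~4 exists and is at most $8J+4$. Thus the algorithm is well defined, and $|X_\gamma|=n_\gamma$.

Distinct rings with the same pair $e$ are disjoint. If $\gamma=(e,y)$ and $\gamma'=(e',y')$ with $e\ne e'$, choose $i\in e\setminus e'$. The coordinate $x_i$ lies in $J^{-1}\ZZ$ on $\gamma'$, but at no point of $X_\gamma$. Hence the sets $X_\gamma$ are pairwise disjoint, and $|X|=N$.

For $p\in\Pi_t$, Theorem~\ref{thm:circle} and \eqref{eq:exact} give
\begin{align*}
Q_X(p)=\sum_{\gamma\in\Gamma}\frac{n_\gamma}{N}\int_\gamma p\,(1+u_\gamma)\rd\lambda_\gamma=(\mu+Dg)(p)=I(p).
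\end{align*}
So $X$ is a spherical $t$-design. The statements on algebraicity and running time are proved in the next subsection.
\end{proof}

\subsection{Construction cost}

We represent the elements of $\Pi_{2t}$ in the basis of monomials of degree at most $2t$ which have degree at most $1$ in $x_0$. There are $\mathcal{O}(t^d)$ of them. The integral of a monomial against $\sigma$ is rational. So is its integral against $\lambda_\gamma$ for $\gamma\in\Gamma$, because $y$ and $r_\gamma^2$ are rational. The operators $A_e$ and $T$ and the kernel $\Phi_t$ have rational coefficients. Thus \eqref{eq:system}, together with the condition $I(g)=0$, is a rational linear system with $\mathcal{O}(t^d)$ unknowns whose entries have length polynomial in $t$ and $\log N$. It can be solved exactly in polynomial time.

On a ring $\gamma$ with $n=n_\gamma$, Algorithm~\ref{alg:circle} works in the number field $\QQ(r_\gamma,\ri,\zeta)$, which has degree at most $4n$. The coefficients $f_k$ are found from $f_0=1$ and the recursion given by $Qf'=-F'f$. Each $k!\,f_k$ is an integer polynomial of degree at most $k$ in the coefficients of $F/Q$. After clearing a common denominator, all numbers which occur therefore have length polynomial in $N$. The integer parts in Step~1 of Algorithm~\ref{alg:circle} and the choice of $a$ require polynomially many sign and zero tests for algebraic numbers of polynomial degree and length. These take polynomial time, see \cite{BPR}.

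Hence all the polynomials $P_\alpha$ are computed exactly in time polynomial in $N$. Their zeros are algebraic, and can be approximated to $b$ binary digits in time polynomial in $N$ and $b$, see \cite{Sch}. This completes the proof of Theorem~\ref{thm:main}.

\begin{remark}
If $N=\mathcal{O}(t^d)$, then $n_\gamma=\mathcal{O}(t)$ by \eqref{eq:Z}. Each point of $X$ is then obtained from one polynomial of degree $\mathcal{O}(t)$ over a field of degree $\mathcal{O}(t)$. Its coordinates therefore have degree $\mathcal{O}(t^2)$ over $\QQ$, in every dimension.
\end{remark}

\begin{remark}
The constants $s$, $\rho$ and $C_d$ are effectively computable, but the values given by the proofs are very large. For moderate $t$, the numerically computed designs of \cite{Wo} are much smaller. We also make no claim about the minimal distance between the points of $X$.
\end{remark}

\end{document}
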